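\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\kk}{\mathbf k}
\newcommand{\tL}{\widetilde L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Global regularity for fractional KdV equations]{Global regularity and rough solutions for weakly dispersive perturbations of Burgers' equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A01, 35B45, 35Q53}
\keywords{Fractional KdV equation, global well-posedness, interaction Morawetz estimate, modified energy}

\begin{abstract}
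We study a class of equations containing the fractional KdV equation
\[\partial_tu-|D|^\alpha\partial_xu=\partial_x(u^2),\qquad 0<\alpha\le1,\]
on the line and on the torus. We prove that all smooth solutions are global in the whole mass-subcritical range $\alpha>\frac12$, as conjectured by Klein and Saut. This was known for $\alpha>\frac23$. On the line we also obtain global existence below the ground state mass for $\alpha=\frac12$, and for small data for the capillary Whitham equation.

These results follow from \emph{a priori} estimates in $H^r$, $r\ge0$, for $r>\max\{1-2\alpha,\frac{5-7\alpha}8\}$ on $\R$ and $r>\max\{1-2\alpha,\frac{1-\alpha}2\}$ on $\T$. We also lower the threshold for local well-posedness, to $s>\max\{1-\alpha,\frac{5-4\alpha}6\}$ on $\R$. The proof uses interaction Morawetz estimates for a partial normal form of the solution, together with a quartic modified energy.
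\end{abstract}
\maketitle

\section{Introduction}

\subsection{Weakly dispersive perturbations of Burgers' equation}
Let $\K=\R$ or $\T=\R/2\pi\mathbb Z$, and let $0<\alpha\le1$. We consider real-valued solutions of
\begin{equation}\label{eq}
\partial_tu-L_{\alpha+1}u=\partial_x(u^2),\qquad u(0)=\varphi,
\end{equation}
where $L_{\alpha+1}$ has symbol $i\omega_{\alpha+1}$ and order $\alpha+1$. The model case $\omega_{\alpha+1}=\xi|\xi|^\alpha$ is the fractional KdV equation (fKdV), which for $\alpha=1$ is the Benjamin-Ono equation. The capillary Whitham equation has $\omega_{\alpha+1}=\xi\,(\xi^{-1}\tanh\xi)^{1/2}(1+\tau\xi^2)^{1/2}$ with $\tau>0$, and so $\alpha=\frac12$.

The flow conserves the $L^2$ norm and a Hamiltonian, whose natural space is $H^{\alpha/2}$. The scaling of fKdV preserves $\dot H^{1/2-\alpha}$, and the conservation laws bound the $H^{\alpha/2}$ norm of every solution when $\alpha>\frac12$. On the basis of numerical simulations, Klein and Saut \cite{KS} conjectured that there is no blow-up in this range.

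\subsection{Review of the well-posedness theory}
The classical energy method gives local well-posedness in $H^s$ for $s>\frac32$ \cite{ABFS}. The problem is quasilinear, and on the line it cannot be solved by iteration in any $H^s$ \cite{MST}. Much is known for stronger dispersion. We refer to \cite{Tao,IT0,GKT,KLV} for the Benjamin-Ono equation and to \cite{HIKK,AL,MZ} for $1<\alpha<2$.

For $0<\alpha<1$, local well-posedness was proved on $\R$ for $s>\frac32-\frac{3\alpha}8$ by Linares, Pilod and Saut \cite{LPS}, and for $s>\frac32-\frac{5\alpha}4$ by Molinet, Pilod and Vento \cite{MPV1}. On $\T$, J\"ockel \cite{Jo} reached $s>\frac32-\alpha$. The closest work to ours is the later paper \cite{MPV2} of Molinet, Pilod and Vento. In both geometries it gives local well-posedness for $s>s_\alpha$, with a lifespan depending only on the $H^r$ norm for $r>\widetilde s_\alpha$, where
\[
s_\alpha=\max\Big\{1-\frac{3\alpha}4,\ \frac32(1-\alpha),\ \frac32-\frac\alpha{1-\alpha}\Big\},\quad
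\widetilde s_\alpha=\max\Big\{\frac12-\frac\alpha4,\ 1-\alpha,\ \frac32-\frac\alpha{1-\alpha}\Big\}.
\]
This yields global regularity for $\alpha>\frac23$, and global well-posedness in the energy space for $\alpha>\frac45$. To our knowledge these are the best previous ranges.

\subsection{Statements of the results}
Our thresholds for \emph{a priori} estimates and for well-posedness are
\[
r_\alpha=\begin{cases}\max\{1-2\alpha,\frac{5-7\alpha}8\}&\text{on }\R,\\[2pt] \max\{1-2\alpha,\frac{1-\alpha}2\}&\text{on }\T,\end{cases}
\qquad
s^*_\alpha=\begin{cases}\max\{1-\alpha,\frac{5-4\alpha}6\}&\text{on }\R,\\[2pt] \max\{1-\alpha,\frac{5-3\alpha}6,\frac12\}&\text{on }\T.\end{cases}
\]
We have $r_\alpha<\widetilde s_\alpha$ for all $\alpha$. We have $s^*_\alpha<s_\alpha$ for all $\alpha$ on $\R$, and for $\alpha<\frac23$ on $\T$.

\begin{hypothesis}\label{hyp}
The function $\omega_{\alpha+1}$ is real, odd and continuous, and $\omega_{\alpha+1}(\xi)/\xi$ is locally bounded. For some $\xi_0>0$ it is smooth on $[\xi_0,\infty)$, where
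\[|\omega_{\alpha+1}^{(j)}(\xi)|\lesssim_j\xi^{\alpha+1-j}\quad(j\ge0),\qquad|\omega_{\alpha+1}''(\xi)|\gtrsim\xi^{\alpha-1}.\]
\end{hypothesis}

We assume this throughout. It holds for fKdV and for the capillary Whitham, intermediate long wave and Smith equations. Unlike \cite{MPV2}, we bound derivatives of all orders at high frequency.

\begin{theorem}[\emph{A priori} estimates]\label{th:ap}
Let $0<\alpha\le1$, $r>r_\alpha$ and $s\ge r\ge0$. There are $c_0,n_0,C_0>0$ with the following property. If $\varphi\in H^\infty(\K)$ and $\|\varphi\|_{H^r}\le\rho$, then the smooth solution of \eqref{eq} exists on $[0,T]$, where $T=c_0(1+\rho)^{-n_0}$, and
\[\|u\|_{L^\infty_TH^s}\le C_0\|\varphi\|_{H^s}.\]
\end{theorem}

\begin{theorem}[Local well-posedness]\label{th:lwp}
Assume in addition that $s>s_\alpha^*$. Then the smooth flow has a unique continuous extension
\[\{\varphi\in H^s(\K):\|\varphi\|_{H^r}<\rho\}\longrightarrow C([0,T]:H^s(\K)),\]
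with the same $T$. The extension solves \eqref{eq} in the sense of distributions.
\end{theorem}

\begin{theorem}[Global well-posedness]\label{th:gwp}
Let $s>s^*_\alpha$.
\begin{itemize}
\item[(i)] Let $\K\in\{\R,\T\}$ and $\frac12<\alpha\le1$. Then \eqref{eq} is globally well-posed in $H^s(\K)$. In particular all smooth solutions are global. On $\R$, the energy space is included as soon as $\alpha>\frac57$.
\item[(ii)] Let $\K=\R$ and $\frac5{11}<\alpha\le\frac12$. An $H^s$ solution continues as long as its $H^{\alpha/2}$ norm stays bounded. It is global if $\|\varphi\|_{H^{\alpha/2}}$ is small.
\item[(iii)] Let $\K=\R$ and $\alpha=\frac12$. An $H^s$ solution is global if $\|\varphi\|_{L^2}$ is small. For fKdV it is enough that $\|\varphi\|_{L^2}<\|Q\|_{L^2}$, where $Q$ is the ground state of $|D|^{1/2}Q+Q=Q^2$.
\end{itemize}
\end{theorem}

\begin{remark}
Uniqueness in Theorem \ref{th:lwp} is uniqueness among limits of smooth solutions. Where the theorem of \cite{MPV2} applies, its solutions are such limits, so they inherit the lifespan of Theorem \ref{th:ap}. This includes the case $\K=\T$, $\alpha>\frac23$, in which $s_\alpha$ is smaller than $s^*_\alpha$.
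\end{remark}

\begin{remark}
We do not claim that $r_\alpha$ and $s_\alpha^*$ are optimal. We do not obtain well-posedness in $H^{\alpha/2}(\R)$ for $\frac12<\alpha\le\frac57$, nor statement (ii) for $\frac13<\alpha\le\frac5{11}$. The index $\frac{5-7\alpha}8$ has a simple meaning. Rescaled to unit frequency, an $H^r$ wave of frequency $N$ has size $\epsilon=N^{1/2-\alpha-r}$ and must be followed for a time $N^{1+\alpha}$. At this index that time equals $\epsilon^{-8}$, the time scale reached in \cite{IT2} for focusing cubic flows.
\end{remark}

\subsection{Strategy of the proof}
We prove bilinear $L^2$ estimates directly for the nonlinear flow, on a time interval that does not shrink with the frequency. They come from interaction Morawetz identities, which were introduced in \cite{CKSTT2} and developed in one dimension in \cite{CGT,PV}. We follow the scheme that Ifrim and Tataru devised for cubic equations \cite{IT1,IT2,IT3,IT4}. From them we take the bootstrap of translated bilinear bounds with frequency envelopes, and the control of Strichartz norms by $\partial_x|u|^2$ in the focusing case.

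Here the nonlinearity is quadratic, and its full normal form is unbounded. As in \cite{IT0,AL}, we remove only a bounded part of it. In contrast with those papers, we keep the whole transport term and use no gauge transform. We apply the normal form both to a frequency piece $u_k$ and to $Du_k$. This gives two approximate solutions of the same linear equation, and hence mass and momentum densities with the same transport velocity. The transport term then contributes to the Morawetz identity only a term with a null structure.

The energy estimate starts from a symmetrized cubic correction, as in \cite{MPV2}. We add a quartic correction, in the spirit of \cite{CKSTT1}, on certain nonresonant frequency blocks. The worst quintic term is handled by a parity cancellation.

Section \ref{s2} contains the notation and Section \ref{s3} the linear Morawetz estimates. In Section \ref{s4} we set up the bootstrap and prove the bilinear estimates. Sections \ref{s5} and \ref{s6} give the energy estimates for solutions and for the linearized equation. The theorems are proved in Section \ref{s7}, and the symbol estimates in Appendix \ref{app}. The line and the torus are treated together.

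\section{Notation and preliminary estimates}\label{s2}

\subsection{Notation}
We write $D=-i\partial_x$, $x_+=\max\{x,0\}$, $f^h=f(\cdot+h)$ and $F[x,y]=\frac{F(x)-F(y)}{x-y}$. We always have $T\le1$, and we abbreviate $L^p([0,T]:L^q(\K))$ to $L^pL^q$, and to $L^p_{T,x}$ if $p=q$.

After changing $x$ to $-x$ or $u$ to $-u$, equation \eqref{eq} reads
\begin{equation}\label{u}
\partial_tu+i\omega(D)u+\partial_x(u^2)=ig(D)u .
\end{equation}
Here $\omega$ is odd and smooth on $\R$, $|\omega^{(j)}|\lesssim\langle\xi\rangle^{\alpha+1-j}$, and $\omega''\gtrsim\xi^{\alpha-1}$ for large positive $\xi$. The function $g$ is real, odd, bounded and compactly supported. We set $c(\xi)=\omega(\xi)/\xi$ and $\Omega_n=\omega(\xi_1)+\dots+\omega(\xi_n)$. We also consider real solutions of
\begin{equation}\label{W}
\partial_tW+i\omega(D)W+2u\,\partial_xW=ig(D)W .
\end{equation}
For such $W$, the function $\partial_xW$ solves the linearization of \eqref{u}. Note that $u$ itself solves \eqref{W}.

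We fix a large integer $J$, and then $\delta>0$ such that $J\delta$ is small. Let $\phi\ge0$ be smooth, even and supported in $[-1,1]$, with $\sum_k\phi(\cdot-k)=1$. For $k\in\mathbb Z$ put
\[\phi_k(\xi)=\phi(\delta^{-1}\operatorname{arsinh}\xi-k),\quad\zeta_k=\sinh\delta k,\quad N_k=\cosh\delta k,\quad u_k=\phi_k(D)u,\]
and $I_k=\{|\xi-\zeta_k|\le4\delta N_k\}$. Then $\phi_k$ is supported in the middle half of $I_k$, and $u_{-k}=\overline{u_k}$ for real $u$. We write $N_{kl}=\max\{N_k,N_l\}$. The pair $(k,l)$ is \emph{transversal} if $||k|-|l||\ge J$. Implicit constants may depend on $J$ and $\delta$, except in terms where $J$ or $\delta$ is displayed.

\subsection{Multilinear forms}
Let $\Pi_\sigma(f_1,\dots,f_n)$ be the multilinear operator with symbol $\sigma(\xi_1,\dots,\xi_n)$, normalized so that $\Pi_1$ is the product. Let $A$ be the algebra of Fourier transforms of finite measures. If $\sigma\in A$, then on $\R$ and on $\T$
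\begin{equation}\label{avg}
\Pi_\sigma(f_1,\dots,f_n)=\int f_1^{h_1}\cdots f_n^{h_n}\,d\mu(h),\qquad\|\mu\|=\|\sigma\|_A .
\end{equation}
All our bounds for products hold uniformly under translations of the factors. By \eqref{avg} they therefore apply to $\Pi_\sigma$, and we use this without comment. The $A$ norm on a set means the least norm of an extension.

Let $\Gamma^n=\{\xi_1+\dots+\xi_n=0\}$. We regard the symbol of an $(n-1)$-linear operator as a function on $\Gamma^n$. Such a function is a \emph{symbol of size $w$} if, after a variable of largest modulus is eliminated, $|\prod_i(\langle\xi_i\rangle\partial_i)^{a_i}\sigma|\lesssim_aw$ for all $a$. On a region where each $\langle\xi_i\rangle$ has a fixed dyadic size, its $A$ norm is then $O(w)$.

A \emph{block} is a tuple $\kk=(k_1,\dots,k_n)$ with $|\sum\zeta_{k_i}|\le C\delta M$, where $M=\max N_{k_i}$. We identify it with the corresponding frequency region, and we always assume that $M$ is large. Only blocks contribute to the forms below, and there are $O(\log^nM)$ blocks for each dyadic size of $M$. For $n=4$ we denote the numbers $N_{k_i}$, in increasing order, by $L_1\le L_2\le L_3\le L_4=M$. Then $L_3\sim M$. The block is \emph{separated} if, in this order, the first and third indices are transversal and so are the second and fourth.

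\begin{lemma}\label{comb}
If a block of four indices is not separated, then up to a permutation and errors $O(J\delta M)$ its frequencies are $(\zeta,-\zeta,\zeta,-\zeta)$ or $(\zeta,\zeta,\zeta,-3\zeta)$, with $|\zeta|\sim M$.
\end{lemma}
\begin{proof}
Three of the frequencies have the same modulus up to $O(J\delta M)$, and the fourth is minus their sum, with the same error.
\end{proof}
We call such blocks \emph{diagonal} and \emph{harmonic} respectively. A harmonic block contains a transversal pair.

\begin{lemma}\label{null}
Let $y$ have spectrum in $[N/4,4N]$, and let $\sigma$ be a real function on $\R^4$ with $|\partial^a\sigma|\lesssim N^{-|a|}$. There is a measure $\mu$ of mass $O(1)$ such that
\[|\im\Pi_\sigma(y,\bar y,y,\bar y)|\le N^{-1}\int|\partial_x(y^{h_1}\bar y^{h_2})|\,|y^{h_3}|\,|y^{h_4}|\,d\mu(h).\]
\end{lemma}
\begin{proof}
Let $\zeta=\frac14(\xi_1-\xi_2+\xi_3-\xi_4)$. By Taylor's formula,
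\[\sigma=\sigma(\zeta,-\zeta,\zeta,-\zeta)+\sum_{i\text{ odd},\,j\text{ even}}(\xi_i+\xi_j)\sigma_{ij},\]
where $\|\sigma_{ij}\|_A\lesssim N^{-1}$ on the relevant region. The first term produces a real function, because $\zeta$ is invariant under $\xi\mapsto-(\xi_2,\xi_1,\xi_4,\xi_3)$. We apply \eqref{avg} to the others.
\end{proof}

\section{Interaction Morawetz estimates}\label{s3}

For a real function $b$, let $\mathcal L_b=\partial_t+i\omega(D)+2b\partial_x+b_x$. Let $\mathcal J(y,z)$ be the form with symbol $\omega[\xi_1,\xi_2]$ acting on $\hat y(\xi_1)\overline{\hat z(\xi_2)}$. A direct computation gives
\begin{equation}\label{flux}
\partial_t(y\bar z)+\partial_x\big(\mathcal J(y,z)+2by\bar z\big)=(\mathcal L_by)\bar z+y\,\overline{\mathcal L_bz}.
\end{equation}

\begin{proposition}\label{mor}
Let $k\ge l\ge0$, with $N=N_k$ large. Let $v,\tilde v$ have spectrum in $I_k$ and $v',\tilde v'$ in $I_l$, all smooth and of norm $O(1)$ in $L^\infty L^2$. Let $b,b'$ be real, smooth and bounded by $\delta N^\alpha$. Let $\Sigma$ bound the $L^1_{T,x}$ norms of
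\[\re(\bar v\,\mathcal L_bv),\qquad\re(\bar v\,\mathcal L_b\tilde v+\bar{\tilde v}\,\mathcal L_bv),\]
and of the same expressions with primes. Put $\Theta=N^{-\alpha}(1+\Sigma)+T\,\mathbf 1_{\K=\T}$.
\begin{itemize}
\item[(i)] If $k-l\ge J/2$, then $\sup_h\|v\,v'^h\|_{L^2_{T,x}}^2\lesssim\Theta$.
\item[(ii)] Let $z=N_k\tilde v-Dv$ and $z'=N_l\tilde v'-Dv'$, and set
\[Y=\sup_h\|(b-b'^h)v\,v'^h\|_{L^2_{T,x}},\qquad Z=\sup_h\big(\|z\,v'^h\|_{L^2_{T,x}}+\|v\,z'^h\|_{L^2_{T,x}}\big).\]
Then $X:=\sup_h\|\partial_x(v\,\overline{v'^h})\|_{L^2_{T,x}}$ satisfies $X^2\lesssim N^2\Theta+Z^2+N^{2-2\alpha}Y^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $G$ be the bounded odd function whose derivative is the Dirac mass on $\R$, and the Dirac mass minus $\frac1{2\pi}$ on $\T$. Put
\[\mathcal I(\varrho,\varrho')=\iint G(x-y)\varrho(x)\varrho'(y)\,dx\,dy.\]
If $\varrho,\varrho'$ have fluxes $j,j'$, then $\frac d{dt}\mathcal I=\int(j\varrho'-\varrho j')\,dx$, up to the source terms and, on $\T$, the term $\frac1{2\pi}(\int\varrho\int j'-\int j\int\varrho')$. Take $\varrho=|v|^2$ and $\varrho'=|v'|^2$. Their fluxes are $O(N^\alpha)$ in $L^\infty L^1$. So these extra terms, integrated in time, and the boundary values of $\mathcal I$ add up to $O(N^\alpha\Theta)$.

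Let $\mathcal T(y_1,y_2,y_3,y_4)=\int\big(\mathcal J(y_1,y_2)y_3\bar y_4-y_1\bar y_2\mathcal J(y_3,y_4)\big)dx$. Its symbol lives on the set where $\xi_1-\xi_4=\xi_2-\xi_3=:\eta$, and it equals
\[\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]=\eta H,\qquad H=\int_0^1\omega'\big[\tau\xi_1+(1-\tau)\xi_2,\ \tau\xi_4+(1-\tau)\xi_3\big]\,d\tau .\]
We rescale $I_k^2\times I_l^2$ to a unit cube and use Lemma \ref{A1}(a). This gives
\[\|\eta H-(\zeta_k-\zeta_l)H_0\|_A\lesssim\delta N^\alpha,\qquad\|H-H_0\|_A\lesssim\delta N^{\alpha-1},\]
where $H_0=\omega'[\zeta_k,\zeta_l]\gtrsim N^{\alpha-1}$. These constants are independent of $J$ and $\delta$.

(i) By \eqref{flux},
\[\int_0^T\Big(\mathcal T(v,v,v',v')+2\int(b-b')|vv'|^2dx\Big)dt=O(N^\alpha\Theta).\]
Since $\zeta_k-\zeta_l\gtrsim J\delta N$, the left side is at least
\[C^{-1}J\delta N^\alpha\|vv'\|_{L^2_{T,x}}^2-C\delta N^\alpha\sup_h\|v\,v'^h\|_{L^2_{T,x}}^2 .\]
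The same holds for every translate of $(v',b')$. We take the supremum and use that $J$ is large.

(ii) Let $p=N_k\re(\tilde v\bar v)$ and $p'=N_l\re(\tilde v'\bar v')$. We differentiate $\mathcal I(p,\varrho')-\mathcal I(\varrho,p')$. Up to $O(N^{1+\alpha}\Theta)$, the time integral of
\[\re\big(\mathcal T(N_k\tilde v,v,v',v')-\mathcal T(v,v,v',N_l\tilde v')\big)+2\int(b-b')(p\varrho'-\varrho p')\,dx\]
vanishes. Substitute $N_k\tilde v=Dv+z$ and $N_l\tilde v'=Dv'+z'$. The part of the $\mathcal T$ terms without $z,z'$ has symbol $\eta^2H$. It contributes
\[H_0\|\partial_x(v\bar v')\|_{L^2_{T,x}}^2+O(\delta N^{\alpha-1}X^2).\]
In the other part we let $\eta$ act on the second and third factors, and obtain $O(N^{\alpha-1}XZ)$. Finally,
\[p\varrho'-\varrho p'=\re\big[\big(D(v\bar v')+z\bar v'-v\bar z'\big)\bar vv'\big],\]
so the transport term is $O((X+Z)Y)$. We take the supremum over translates and conclude by Young's inequality, since $\delta$ is small.
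\end{proof}

\section{Bilinear estimates for solutions}\label{s4}

\subsection{The bootstrap}
We fix exponents $r,m,\beta$, with $\beta=0$ if $\K=\T$, such that
\begin{equation}\label{P}
\begin{gathered}
0\le r<1,\qquad0\le\beta<\alpha,\qquad1-\alpha<m<1,\\
2-\beta\le3m<1+\alpha+2r,\qquad2m+\beta<2\alpha+2r .
\end{gathered}
\end{equation}
With $\lambda=(\frac m2-r)_+$, these imply
\begin{equation}\label{P2}
r>1-2\alpha,\quad r>\tfrac12-\alpha,\quad\beta+2r>1-\alpha,\quad\tfrac m2+r>1-\alpha,\quad\lambda<m-1+\alpha .
\end{equation}
We take $J$ so large that $40/J<\alpha-(\frac12-r)_+$. For \eqref{W} we also need an exponent $s$ with
\begin{equation}\label{L}
r<s<1,\qquad2s>1-\alpha+m,\qquad2s+\beta>1 .
\end{equation}
Since $m>1-\alpha$, $3m>2-\alpha$ and $\beta<\alpha$, it follows that
\begin{equation}\label{L2}
s>1-\alpha,\quad s>\tfrac32-\alpha-m,\quad2s>1-2\alpha+m+\beta,\quad2s+\beta>\tfrac32-\alpha .
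\end{equation}

Fix $S\ge3$. An \emph{envelope} is a positive even sequence $(d_k)$ such that, for $k\ge0$, $N_k^rd_k$ is nonincreasing and $N_k^Sd_k$ is nondecreasing. We write $d(M)$ for $d_k$ with $N_k\sim M$. Thus
\begin{equation}\label{env}
d(M)\lesssim d_0M^{-r},\qquad d(M)\lesssim(N/M)^rd(N)\quad\text{for }M\gtrsim N .
\end{equation}

\begin{proposition}\label{main}
There are $c_0,n_0>0$ such that the following holds for $R\ge1$ and $T\le c_0R^{-n_0}$. Let $(d_k)$ be an envelope, and let $u\in C([0,T]:H^\infty)$ solve \eqref{u} with $\|u(0)\|_{L^2}\le d_0\le R$ and $\|u_k(0)\|_{L^2}\le d_k$ for all $k$.
\begin{itemize}
\item[(i)] Then $\|u_k\|_{L^\infty L^2}\le2d_k$ for all $k$.
\item[(ii)] Assume also \eqref{L} and $d_k\le RN_k^{-s}$. If $W\in C([0,T]:H^\infty)$ solves \eqref{W} and $\|W_k(0)\|_{L^2}\le N_k^{-1/2}$ for all $k$, then $\|W_k\|_{L^\infty L^2}\le2N_k^{-1/2}$ for all $k$.
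\end{itemize}
\end{proposition}

The proof occupies Sections \ref{s4}--\ref{s6}. Each of $(U,e_k)$ and $(U',e'_k)$ denotes either $(u,d_k)$ or, in case (ii), $(W,N_k^{-1/2})$. Define
\[w_{kl}=N_{kl}^{-\beta/2+2(1-||k|-|l||/J)_+},\]
so that $w_{kl}=N_{kl}^{-\beta/2}$ for transversal pairs. We assume, for all $k,l\ge0$ and all $h$,
\begin{align}
\|U_k\|_{L^\infty L^2}&\le2e_k,\label{B1}\\
\|\partial_x(U_k\overline{U_l'^{h}})\|_{L^2_{T,x}}&\le N_{kl}^{3m/2}e_ke_l',\label{B2}\\
\|U_kU_l'^{h}\|_{L^2_{T,x}}&\le w_{kl}\,e_ke'_l .\label{B3}
\end{align}
The best constants in these inequalities are continuous in $T$, since the solutions are smooth and $e_k\ge e_0N_k^{-S}$. It therefore suffices to improve all three by a fixed factor.

From now on, implicit constants may grow polynomially in $R$. The letter $\gamma$ denotes a small positive exponent, which may decrease from line to line and absorbs logarithms. We choose a frequency threshold $N_*=(CR)^C$, and then $T\le N_*^{-C}$. Thus a factor $N_*^{-\gamma}$ or $T^{1/2}N_*^{O(1)}$ beats any implicit constant.

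We have $\|\varrho\|_{L^\infty}\lesssim\|\varrho_x\|_{L^2}^{2/3}\|\varrho\|_{L^1}^{1/3}+\|\varrho\|_{L^1}$. Applied to $\varrho=|U_k|^2$, this and \eqref{B1}--\eqref{B2} give the Strichartz estimate
\begin{equation}\label{S}
\|U_k\|_{L^6L^\infty}\lesssim N_k^{m/2}e_k .
\end{equation}
In particular $\|u_k\|_{L^6L^\infty}\lesssim N_k^\lambda$. By Bernstein's inequality, $\|u_k\|_{L^\infty_{T,x}}\lesssim N_k^{1/2-r}$ and $\|W_k\|_{L^\infty_{T,x}}\lesssim1$.

\subsection{The normal form}
Let $k\ge0$ and $N=N_k$, and let $\chi$ be either $\phi_k$ or $\xi\phi_k/N$. If $N<N_*$, we set $q=0$ and $b=0$. If $N\ge N_*$, let $\psi$ be a smooth even cutoff at scale $\delta N$, equal to $1$ for $|\xi|\le\delta N$ and to $0$ for $|\xi|\ge2\delta N$. We set $b=\psi(D)u$ and $q=\Pi_B(u,U)$, where
\begin{equation}\label{defB}
B(\xi_1,\xi_2)=\frac{2\xi_2\chi(\xi_1+\xi_2)-\psi(\xi_1)(\xi_1+2\xi_2)\chi(\xi_2)}{\omega(\xi_1+\xi_2)-\omega(\xi_1)-\omega(\xi_2)} .
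\end{equation}
In both cases we put
\[v=\chi(D)U+q,\qquad f=\mathcal L_bv .\]
The function $v$ has spectrum in $I_k$, and $b$ does not depend on $\chi$.

Let $N\ge N_*$. The quadratic part of $\mathcal L_b\chi(D)U$ has as symbol $-i$ times the numerator in \eqref{defB}, so $q$ cancels it. Hence
\begin{equation}\label{f}
f=-\Pi_B(\partial_x(u^2),U)-2\Pi_B(u,u\,\partial_xU)+(2b\partial_x+b_x)\Pi_B(u,U)+f_g,
\end{equation}
where $f_g=\Pi_B(ig(D)u,U)+\Pi_B(u,ig(D)U)$. If $U=u$, we may replace $B$ by its symmetrization $B^{\rm s}$, and then
\begin{equation}\label{fs}
f=-2\Pi_{B^{\rm s}}(\partial_x(u^2),u)+(2b\partial_x+b_x)\Pi_{B^{\rm s}}(u,u)+f_g .
\end{equation}

We say that a function $y$ is \emph{$l$-controlled by $\epsilon$} if $\|y\|_{L^6L^\infty}\lesssim N_l^{m/2}\epsilon$ and $\|U_j^hy\|_{L^2_{T,x}}\lesssim w_{jl}e_j\epsilon$ for all $j$ and $h$ and for each choice of $U$. By \eqref{B3} and \eqref{S}, $U_l$ is $l$-controlled by $e_l$.

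\begin{lemma}\label{lq}
We have
\begin{equation}\label{q12}
\|q\|_{L^\infty L^2}\lesssim N^{-\gamma}e_k,\qquad\|q\|_{L^6L^2}\lesssim N^{m-1-\gamma}e_k .
\end{equation}
If $y$ is $l$-controlled by $\epsilon$, then
\begin{equation}\label{q3}
\|q^hy\|_{L^2_{T,x}}\lesssim N^{-\gamma}w_{kl}\,e_k\,\epsilon .
\end{equation}
Consequently $v$ is $k$-controlled by $e_k$.
\end{lemma}

\begin{proof}
We decompose the two inputs of $q$ and use Lemma \ref{A2}(a).

\smallskip\noindent\textbf{Unbalanced terms:} one input has frequency at most $\delta N$. The other then has an index $j$ with $|j-k|\le10$, and the symbol has size $N^{-\alpha}$. We place the low input in $L^\infty_x$. If it is $u$, we gain $N^{(1/2-r)_+-\alpha}$ in $L^\infty L^2$ and $N^{\lambda-\alpha}$ in $L^6L^2$, up to logarithms. If it is $W$, we gain $N^{1/2-\alpha-s}$ in both norms, since $d_k\lesssim N^{1/2-s}e_k$. So \eqref{q12} follows from \eqref{P2} and \eqref{L2}. Since $w_{jl}\lesssim N^{20/J}w_{kl}$, our choice of $J$ also gives \eqref{q3}.

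\smallskip\noindent\textbf{Balanced terms:} both inputs have frequency $\sim M\gtrsim N$. Call this part $q^M$. For $U=u$ the symbol has size $M^{-\alpha}$, so
\[\|q^M\|_{L^\infty L^2}\lesssim M^{1/2-r-\alpha}d_k,\qquad\|q^M\|_{L^6L^2}\lesssim M^{m/2-r-\alpha}d_k .\]
For $U=W$ it has size $M^{1-\alpha}/N$. Bernstein's inequality from $L^1$ to $L^2$ on the output gives $\|q^M\|_{L^\infty L^2}\lesssim M^{1/2-\alpha-s}e_k$. These bounds sum to \eqref{q12}.

If $N_l\lesssim M$, we multiply the $L^6L^2$ bounds by $\|y\|_{L^6L^\infty}\lesssim M^{m/2}\epsilon$. The resulting exponents $m-r-\alpha$ and $\frac12-\alpha-s+\frac m2$ are less than $-\frac\beta2$, by \eqref{P} and \eqref{L2}. If $N_l\gg M$, we pair $y$ with an input $u$, to which it is transversal, and place the other input in $L^\infty_{T,x}$. This gains $M^{1/2-r-\alpha}$ for $U=u$ and $M^{1-\alpha-s}$ for $U=W$. Summing over $M$ proves \eqref{q3}.

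The last assertion follows from \eqref{q3} with $y=U'_j$, and from the bound $\|q\|_{L^6L^\infty}\lesssim N^{m-1/2}e_k\le N^{m/2}e_k$.
\end{proof}

The first bound in \eqref{q12} uses only \eqref{B1}. It therefore gives $\|f_g\|_{L^\infty L^2}\lesssim N^{-\gamma}e_k$ as well.

\begin{proposition}\label{source}
Let $f$ and $v$ be built from the same $U$ and $k$, with possibly different choices of $\chi$. Then
\[\|\re(f\bar v)\|_{L^1_{T,x}}\lesssim e_k^2\cdot\begin{cases}T^{1/2}N_*^{O(1)}&\text{if }N<N_*,\\N^{\alpha-\beta-\gamma}&\text{if }N\ge N_*,\ U=u,\\N^{-\gamma}&\text{if }N\ge N_*,\ U=W.\end{cases}\]
\end{proposition}

\begin{proof}[Proof for $U=u$] (The case $U=W$ is in Section \ref{s6}.)
If $N<N_*$, conservation of mass and Bernstein's inequality give $\|f\|_{L^\infty L^2}\lesssim N_*^{3/2}d_0^2+d_k\lesssim N_*^{S+3/2}d_k$.

Let $N\ge N_*$. The term $f_g$ is acceptable. We decompose the three inputs of the cubic part of $f$, which gives blocks $(k_1,k_2,k_3,-k)$. On each set of permutations of the inputs we may use either \eqref{f} or \eqref{fs}. The symbols are bounded in Lemma \ref{A2}(b). We omit logarithms.

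\smallskip\noindent\textbf{Separated blocks.} We use two transversal bilinear estimates, which gain $M^{-\beta}$. If $M\sim N$, the block contributes at most
\[L_2N^{-\alpha}\,N^{-\beta}L_2^{-r}d_k^2\lesssim N^{1-\alpha-\beta-r}d_k^2 .\]
If $M\gg N$, it contributes at most
\[M^{1-\alpha-\beta}d(M)^2d_k\lesssim M^{1-\alpha-\beta-2r}N^rd_k^2 .\]
By \eqref{P2} this is summable in $M$, with the same result, and $1-\alpha-\beta-r<\alpha-\beta$.

\smallskip\noindent\textbf{Harmonic and diagonal blocks.} Here $M\sim N$. We claim the bound $N^{2m-\alpha-2r}d_k^2$, which is acceptable by \eqref{P}. For a harmonic block, one transversal pair and \eqref{S} give $N^{1-\alpha-\beta/2+m/2-2r}d_k^2$, and $1-\frac\beta2\le\frac{3m}2$.

For a diagonal block we write $v=\chi(D)u+q$. The part with $q$ is bounded by $N^{1-\alpha}N^{m-2r}N^{m-1}d_k^2$, using \eqref{S} twice and \eqref{q12}. For the other part we use \eqref{fs}, in which the terms containing $b$ vanish on these blocks. If the two factors of $\partial_x(u^2)$ have frequencies of opposite signs, then \eqref{B2} and \eqref{S} give $N^{-\alpha}N^{3m/2}N^{m/2}d_k^4$, as claimed. If they have the same sign, the symbol is $iN^{1-\alpha}$ times a real function that is smooth at scale $N$. Since we take the real part, Lemma \ref{null} applies, with $y$ a sum of $O(1)$ pieces $u_j$, and gives the same bound.
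\end{proof}

\subsection{Improvement of the bilinear bounds}
By symmetry let $k\ge l$, and put $N=N_k$. If $N<N_*$, both \eqref{B2} and \eqref{B3} improve by Bernstein's inequality and the smallness of $T$. The same holds for \eqref{B3} if $k-l\le J/2$, since then $w_{kl}\ge N^{1/2}$.

Otherwise, let $v,\tilde v$ be the two normal forms of $U$ at index $k$, with $\chi=\phi_k$ and $\chi=\xi\phi_k/N_k$. Let $v',\tilde v'$ be those of $U'$ at index $l$. We divide them by $e_k$ and $e'_l$, and apply Proposition \ref{mor}. The condition on $b,b'$ holds because $(\frac12-r)_+<\alpha$. By Proposition \ref{source},
\[\Theta\lesssim N^{-\beta-\gamma}+T\,\mathbf 1_{\K=\T}\lesssim(N_*^{-\gamma}+T)N^{-\beta}.\]
Now $U_kU'_l=vv'-qv'-U_kq'$, and $q'=0$ unless $N_l\ge N_*$. So Proposition \ref{mor}(i) and \eqref{q3} improve \eqref{B3}.

For \eqref{B2}, note that $z=N\tilde q-Dq$, where $\tilde q$ is the quadratic part of $\tilde v$, and similarly for $z'$. Lemma \ref{lq} gives $Z\lesssim N^{m-\gamma}N^{m/2}$. We also have $Y\lesssim N^{\lambda+m/2}\log N$, so that $N^{1-\alpha}Y\lesssim N^{3m/2-\gamma}$ by \eqref{P2}. Since $2-\beta\le3m$, Proposition \ref{mor}(ii) gives $X\lesssim(N_*^{-\gamma}+T^{1/2})N^{3m/2}$.

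It remains to bound $\partial_x(q\bar v')$ and $\partial_x(U_k\bar q')$, in which the derivative costs $O(N)$. For the first we use the second bound in \eqref{q12}. For the second we do the same if $N_l\sim N$, and use \eqref{q3} if $(k,l)$ is transversal. Each is $O(N_*^{-\gamma}N^{3m/2}e_ke'_l)$, so \eqref{B2} is improved.

\section{Energy estimates for solutions}\label{s5}

We now improve \eqref{B1} for $u$. For $N_k<N_*$ this follows from Proposition \ref{source}, since $\frac d{dt}\|v\|_{L^2}^2=2\re\int f\bar v$. The other frequencies are covered by the next result.

\begin{proposition}\label{energy}
If $N=N_k\ge N_*$, then $\|u_k\|_{L^\infty L^2}^2\le\|u_k(0)\|_{L^2}^2+O(N^{-\gamma}d_k^2)$.
\end{proposition}

\begin{proof}
Let $\Lambda_n(\sigma)=\int\Pi_\sigma(u,\dots,u)\,dx$. Apart from the terms containing $g$,
\[\frac d{dt}\Lambda_n(\sigma)=-i\Lambda_n(\Omega_n\sigma)-i\Lambda_{n+1}(\mathcal X\sigma),\]
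where
\[\mathcal X\sigma=\sum_{j=1}^n(\xi_j+\xi_{n+1})\,\sigma(\xi_1,\dots,\xi_j+\xi_{n+1},\dots,\xi_n).\]
Let $\theta=\phi_k^2+\phi_{-k}^2$ and $\nu=\xi\theta$. On $\Gamma^3$ and $\Gamma^4$ define
\begin{equation}\label{a4}
\sigma_3=\frac{\nu(\xi_1)+\nu(\xi_2)+\nu(\xi_3)}{\Omega_3},\qquad a_4=\sum_{1\le i<j\le4}(\xi_i+\xi_j)\sigma_3(\xi_i,\xi_j),
\end{equation}
where the last argument of $\sigma_3$ is omitted. Both vanish unless the largest frequency is $\gtrsim N$. Let $\mathcal N$ be the set of blocks that are harmonic or satisfy $L_1\le\delta L_2$. Put $\phi_\kk=\prod\phi_{k_i}(\xi_i)$, $\sigma_\kk=\phi_\kk a_4/\Omega_4$ and $\tL=\max\{L_2,N\}$. The modified energy is
\[E=\re\Big(\Lambda_2(\theta)+\frac23\Lambda_3(\sigma_3)+\frac13\sum_{\kk\in\mathcal N}\Lambda_4(\sigma_\kk)\Big),\qquad\Lambda_2(\theta)=2\|u_k\|_{L^2}^2 .\]

By Lemma \ref{A3}, $\sigma_3$ has size $M^{-\alpha}$ and $\sigma_\kk$ has size $\tL^{-\alpha}M^{-\alpha}$. We place the two highest factors in $L^2$ and the others in $L^\infty$. Since $(\frac12-r)_+<\alpha$, the cubic and quartic parts of $E$ are $O(N^{-\gamma}d_k^2)$. The same bound holds for the terms of $E'$ in which one factor is replaced by $ig(D)u$. After symmetrization, the rest of $E'$ is
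\[-\frac13\sum_{\kk\notin\mathcal N}\im\Lambda_4(\phi_\kk a_4)+\frac13\sum_{\kk\in\mathcal N}\im\Lambda_5(\mathcal X\sigma_\kk).\]
It suffices to show that a block with largest frequency $K\gtrsim N$ contributes $O(K^{-\gamma}d_k^2)$ after integration in time. Again we omit logarithms.

\medskip\noindent\textbf{The quartic terms.}

\smallskip\noindent\textbf{Region A:} \emph{separated blocks with $L_1\sim L_2$.} By Lemma \ref{A3}(a), \eqref{B3} and \eqref{env}, the contribution is at most
\[L_2^{1-2r}\tL^{-\alpha}M^{-\beta}d(M)^2\lesssim\tL^{(1-2r)_+-\alpha}M^{-\beta}(\tL/M)^{2r}d_k^2 .\]
This is a monomial in $1\le\tL\lesssim M$. At the two endpoints the exponent of $M$ is $-\beta-2r$ and $(1-2r)_+-\alpha-\beta$. Both are negative.

\smallskip\noindent\textbf{Region B:} \emph{diagonal blocks.} Take $\xi_1,\xi_3>0$, and put $p=\xi_1+\xi_2$ and $p'=\xi_1+\xi_4$. By Lemma \ref{A3}(b), $a_4=pp'\sigma$ with $\|\sigma\|_A\lesssim M^{-1-\alpha}$. We decompose dyadically in $|p|+|p'|$. On each annulus, $pp'/(p^2+p'^2)$ has $A$ norm $O(1)$. The factors $p^2$ and $p'^2$ each put one derivative on each of two products of the form \eqref{B2}. The piece $|p|+|p'|\lesssim1$ is bounded by Bernstein's inequality, which costs $M\le M^{3m}$. We obtain
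\[M^{-1-\alpha+3m}d(M)^4\lesssim M^{3m-1-\alpha-2r}d_k^2,\]
which is acceptable by \eqref{P}.

\medskip\noindent\textbf{The quintic terms.}
Label $\kk\in\mathcal N$ so that $N_{k_i}=L_i$. In the $j$-th term of $\mathcal X\sigma_\kk$, the $j$-th factor is replaced by $\partial_x(u^2)$; we say that it \emph{splits}. We decompose the two new factors, and denote the five frequencies by $K_1\le\dots\le K_5=K$. Then
\[K_1\le L_2\lesssim K_3\lesssim M\lesssim K\sim K_4 .\]
We claim that the quintic symbol has $A$ norm
\begin{equation}\label{quint}
\lesssim K_3\,\tL^{-\alpha}M^{-\alpha}.
\end{equation}
The $j$-th term has norm $\lesssim L_j\tL^{-\alpha}M^{-\alpha}$. This proves \eqref{quint} unless $j\in\{3,4\}$, $L_2\ll M$, and one new factor has a frequency $\xi_5$ with $\langle\xi_5\rangle\ll M$. In that case we add the terms $j=3$ and $j=4$ before decomposing the high factors. With $\sigma_\kk$ written as a function of its first three variables, the sum is
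\[(\xi_3+\xi_5)\big(\sigma_\kk(\xi_1,\xi_2,\xi_3+\xi_5)-\sigma_\kk(\xi_1,\xi_2,\xi_3)\big)+(\xi_5-\xi_1-\xi_2)\,\sigma_\kk(\xi_1,\xi_2,\xi_3).\]
The mean value formula now gives \eqref{quint}.

\smallskip\noindent\textbf{Region C:} \emph{the pairs $(K_2,K_4)$ and $(K_3,K_5)$ are transversal.} We place the lowest factor in $L^\infty_{T,x}$ and use \eqref{B3} twice. The contribution is at most
\[K_3^{1-r}\tL^{-\alpha}M^{-\alpha}K_1^{\frac12-2r}K^{-\beta}d(K)^2\lesssim M^{1-\alpha-r}\,\tL^{(\frac12-2r)_+-\alpha}K^{-\beta}(\tL/K)^{2r}d_k^2 .\]
This is a monomial in $1\le\tL\lesssim M\lesssim K$. At $(\tL,M)=(1,1)$, $(1,K)$ and $(K,K)$, the exponent of $K$ is
\[-\beta-2r,\qquad1-\alpha-\beta-3r,\qquad1-2\alpha-\beta-r+(\tfrac12-2r)_+ .\]
All three are negative by \eqref{P2}.

\smallskip
Outside Region C we have $K_2\sim K$. This is clear if $(K_2,K_4)$ is not transversal. If $(K_3,K_5)$ is not, the three highest frequencies have nearly the same modulus, so their sum has size $K$, and again $K_2\sim K$. It follows that $M\sim K$. If $j\in\{3,4\}$, then also $L_2\ge K_2$. So in all cases the symbol has norm $\lesssim K^{1-2\alpha}$. Put
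\[\Xi=K^{\lambda+2m-2\alpha-2r}d_k^2 .\]
This is an acceptable bound, since $\lambda+2m-2\alpha-2r<3m-1-\alpha-2r<0$. We shall use that, by \eqref{S}, the product of the lowest factor and two others is $O(K^{\lambda+m/2}d(K)^2)$ in $L^2_{T,x}$.

\smallskip\noindent\textbf{Region D:} \emph{$K_2\sim K$ and $(K_2,K_5)$ is transversal.} We obtain
\[K^{1-2\alpha}K^{-\beta/2}K^{\lambda+m/2}d(K)^4\lesssim\Xi .\]

\smallskip\noindent\textbf{Region E:} \emph{$(K_2,K_5)$ is not transversal.} The frequencies are then $(\kappa,\zeta,-\zeta,\zeta,-\zeta)$ up to $O(J\delta K)$, with $|\kappa|\lesssim J\delta K$. The lowest factor is transversal to the others. It is not one of the two new factors, for otherwise $\kk$ would be close to the diagonal and not in $\mathcal N$.

\smallskip\noindent\textbf{Subregion E$_1$:} \emph{the new factors have frequencies of opposite signs.} Then $j\in\{1,2\}$. The split factor is $\phi_{k_j}(D)\partial_x(u_l\overline{u_{l'}})$, whose $L^2_{T,x}$ norm is $O(K^{3m/2}d(K)^2)$ by \eqref{B2}.

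If $\alpha\ge\frac12$, we place it in $L^2L^\infty$ by Bernstein's inequality. We pair the lowest factor with a high one, and place the last factor in $L^\infty L^2$. This gives
\[\tL^{\frac12-\alpha}K^{-\alpha+\frac{3m}2-\frac\beta2}d(K)^4\lesssim K^{3m-1-\alpha-2r}d_k^2 .\]
If $\alpha<\frac12$, we use \eqref{S} and \eqref{env} instead, and obtain
\[\tL^{-\alpha}K^{-\alpha}K^{\frac{3m}2}\,\tL^\lambda K^{\frac m2}d(K)^4\lesssim(\tL/K)^{\lambda+2r-\alpha}\,\Xi\lesssim\Xi,\]
because $\lambda+2r\ge\frac m2+r>1-\alpha>\alpha$.

\smallskip\noindent\textbf{Subregion E$_2$:} \emph{the new factors have frequencies of the same sign.} Up to an overall sign, $\kk$ is then close to $(\kappa,\zeta,\zeta,-2\zeta)$, with $L_1\le\delta L_2$. We add the terms with indices $k_1$ and $-k_1$, so that the cutoff in $\kappa$ is even. The quintic symbol is real and has size $K^{1-2\alpha}$. It is smooth at scale $K_1$ in $\kappa$ and at scale $K$ in the other four variables.

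By Lemma \ref{A3}(d), its odd part in $\kappa$ has size $K_1K^{-2\alpha}$. One transversal pair and two uses of \eqref{S} bound this part by
\[K_1^{1-r}K^{-2\alpha-\frac\beta2+m}d(K)^4\lesssim\Xi .\]
The even part can be written as $K^{1-2\alpha}\int\cos(h\kappa)\,\sigma_h\,d\mu(h)$. Here $\mu$ is a positive measure of mass $O(1)$, and the $\sigma_h$ satisfy the hypothesis of Lemma \ref{null} uniformly, with $N$ replaced by $K$. The function $\cos(hD)(u_{k_1}+u_{-k_1})$ is real, so the imaginary part falls on the other four factors. Lemma \ref{null} and \eqref{B2} give
\[K^{1-2\alpha}K^{-1}K^{\frac{3m}2}K^{\lambda+\frac m2}d(K)^4\lesssim\Xi .\]
This was the last case.
\end{proof}

\section{Energy estimates for the linearized equation}\label{s6}

\begin{proof}[Proof of Proposition \ref{source} for $U=W$]
Let first $N<N_*$, so that
\[f=-2\chi(D)(u\,\partial_xW)+i\chi(D)g(D)W.\]
The linear term, and the terms whose inputs have frequency $\lesssim N_*$, contribute $O(TN_*^{O(1)})$. If both inputs have frequency $M\gg N_*$, we pair $u$ with $v$ and place $\partial_xW$ in $L^2_{T,x}$. This gives $T^{1/2}M^{1/2-s-\beta/2}e_k$, which is summable by \eqref{L}.

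Let now $N\ge N_*$. The term $f_g$ is again acceptable. On harmonic and diagonal blocks we place both factors $u$ in $L^6L^\infty$. This gives $N^{1-\alpha+m-2s}e_k^2$, up to a logarithm, which suffices by \eqref{L}.

Consider a separated block. Let $L$ be the frequency of the input $W$, and $K,K'$ those of the inputs $u$. By Lemma \ref{A2}(b) and two bilinear estimates, the block contributes at most $e_k^2\log M$ times
\[\frac{M}{(NL)^{1/2}}\,\frac{L_2}{\max\{L_2,N\}^\alpha}\,(KK')^{-s}M^{-\beta}.\]
There are three cases.
\begin{itemize}
\item If $K,K'$ are the two lowest frequencies, this is $\lesssim L_2^{1-s}M^{-\alpha-\beta}\le M^{1-\alpha-s}$.
\item If exactly one of them is among the two lowest, this is
\[\lesssim M^{\frac12-s-\beta}L_2^{1-\alpha-\min\{s,\frac12\}}.\]
\item If $N,L$ are the two lowest, this is $\lesssim M^{1-2s-\beta}L_2^{\frac12-\alpha}$.
\end{itemize}
By \eqref{L} and \eqref{L2}, each bound is $O(M^{-\gamma})$, both at $L_2=1$ and at $L_2=M$. We conclude by summing over $M\gtrsim N$.
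\end{proof}

Take $\chi=\phi_k$. The identity $\frac d{dt}\|v\|_{L^2}^2=2\re\int f\bar v$, Proposition \ref{source} and \eqref{q12} now improve \eqref{B1} for $W$. This closes the bootstrap and proves Proposition \ref{main}.

\section{Proof of the theorems}\label{s7}

We use the classical theory \cite{ABFS}, which needs only that $L_{\alpha+1}$ is skew-adjoint. Data in $H^\infty$ give a unique smooth solution, which continues as long as its $H^2$ norm is bounded and depends continuously on the data. Along a segment of smooth data the solution is differentiable, and its derivative solves the linearized equation; this follows from the same energy estimates, applied to difference quotients.

\subsection{\emph{A priori} estimates}
By decreasing $r$ we may assume $r<1$ and, unless $s=0$, also $r<s$. Let $m_0=\frac{2-\alpha}3$ on $\R$ and $m_0=\frac23$ on $\T$, and put
\[m_*=\max\{m_0,\ 1-\alpha,\ 2-2\alpha-2r\}.\]
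We take $m$ slightly larger than $m_*$, and $\beta=(2-3m)_+$.

Let us check \eqref{P}. In both geometries, $r>r_\alpha$ implies $r>\frac{5-7\alpha}8$ and $r>\frac23-\alpha$, since these numbers are convex combinations of the two entries defining $r_\alpha$. Hence $m_*<1$ and $m_*<\alpha+r$. Since $2m+\beta=\max\{2m,2-m\}$, the last inequality in \eqref{P} holds. The inequality $3m_*<1+\alpha+2r$ is equivalent to the three conditions
\[r>\tfrac12-\alpha\ \ (\text{on }\T:\ r>\tfrac{1-\alpha}2),\qquad r>1-2\alpha,\qquad r>\tfrac{5-7\alpha}8,\]
all of which hold. The rest of \eqref{P} is immediate.

Let $S=s+3$ and $\varphi\ne0$. The sequence
\begin{equation}\label{dk}
d_k=\|\varphi\|_{L^2}N_k^{-S}+\sup_j\|\varphi_j\|_{L^2}\min\{(N_j/N_k)^r,(N_j/N_k)^S\}
\end{equation}
is an envelope, with $d_0\lesssim\|\varphi\|_{H^r}$. For $r<s'<S$, Young's inequality gives
\[\sum_kN_k^{2s'}d_k^2\lesssim\|\varphi\|_{H^{s'}}^2 .\]
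The tails of this series are uniformly small when $\varphi$ ranges over a compact subset of $H^{s'}$. We apply Proposition \ref{main}(i) with $R=C(1+\rho)$. The case $s'=2$ shows that the solution exists on $[0,T]$, and the case $s'=s$ gives the estimate. For $s=0$ the estimate is the conservation of mass. This proves Theorem \ref{th:ap}.

\subsection{Local existence and continuity of the flow}
Choose $s_1\le s$ with $s^*_\alpha<s_1<1$, and $r_1$ slightly smaller than $s_1$. With $r_1$ in place of $r$, the above choice gives $m_*=\max\{m_0,1-\alpha\}$. The definition of $s^*_\alpha$ then shows that $s_1$ satisfies \eqref{L}. Indeed $2s_1>1-\alpha+m_*$. Moreover $s_1>\frac12$ unless $\K=\R$ and $\alpha>\frac12$, in which case $\beta$ is close to $\alpha$ and $2s_1+\alpha>\frac{5-\alpha}3>1$.

Let $\varphi\in H^s$ with $\|\varphi\|_{H^r}<\rho$. Let $\varphi^n$ be its smooth truncation to frequencies $\lesssim2^n$, by a multiplier with values in $[0,1]$, and let $u^n$ be the corresponding solution. We can write $\varphi^{n+1}-\varphi^n=\partial_xW^n$ with $\|W^n\|_{H^{1/2}}\lesssim2^{-n/2}\|\varphi\|_{L^2}$.

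By Theorem \ref{th:ap}, the solutions with data $\varphi^n+\tau\partial_xW^n$, $0\le\tau\le1$, exist on $[0,T]$ and are uniformly bounded in $H^s$. Their $\tau$-derivative is $\partial_xW$, where $W$ solves \eqref{W} with datum $W^n$. We apply Proposition \ref{main}(ii) on a number of consecutive intervals that depends only on $\|\varphi\|_{H^s}$, and integrate in $\tau$. This gives
\[\|u^{n+1}-u^n\|_{L^\infty_TH^{-1}}\le C(\|\varphi\|_{H^s})\,2^{-n/2}.\]
Also $\|u_k^n\|_{L^\infty L^2}\le2d_k$ for all $n$, where $(d_k)$ is the envelope \eqref{dk} of $\varphi$. Hence $u^n$ converges in $C([0,T]:H^s)$, uniformly for $\varphi$ in compact sets. Each map $\varphi\mapsto u^n$ is continuous, so the limit is continuous in $\varphi$. It solves the equation because $s>0$, and it is the classical solution when $\varphi$ is smooth. The extension is unique by density. This proves Theorem \ref{th:lwp}.

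\subsection{Global well-posedness}
Let $\K=\R$ and $\alpha>\frac57$. Then we may take $r=0$, and we iterate Theorem \ref{th:lwp} using the conservation of mass. In this range $s^*_\alpha<\frac\alpha2$, so the energy space is included.

In all the other cases of Theorem \ref{th:gwp} we have $r_\alpha<\frac\alpha2\le s^*_\alpha$. Taking $r=\frac\alpha2$, we see that a solution continues as long as its $H^{\alpha/2}$ norm is bounded. With the signs of \eqref{u}, the Hamiltonian is
\[\mathcal H(u)=\frac12\int u\,\frac{\omega-g}{\xi}(D)u\,dx+\frac13\int u^3dx .\]
It is conserved by smooth solutions, and by $H^s$ solutions through approximation. We have $(\omega-g)/\xi\ge C^{-1}\langle\xi\rangle^\alpha-C$. So the Gagliardo-Nirenberg inequality gives
\[\|u\|_{H^{\alpha/2}}^2\lesssim|\mathcal H(\varphi)|+\|\varphi\|_{L^2}^2+\|\varphi\|_{L^2}^{3-1/\alpha}\|u\|_{H^{\alpha/2}}^{1/\alpha}.\]
This bounds $\|u\|_{H^{\alpha/2}}$ if $\alpha>\frac12$, and also if $\alpha=\frac12$ and the mass is small. For small data in $H^{\alpha/2}$ it does so by a continuity argument.

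Finally, $Q$ optimizes the Gagliardo-Nirenberg inequality \cite{FL}, and it satisfies the Pohozaev identity $\||D|^{1/4}Q\|_{L^2}^2=\frac23\int Q^3$. Therefore
\[\int|u|^3\le\frac32\,\frac{\|u\|_{L^2}}{\|Q\|_{L^2}}\,\||D|^{1/4}u\|_{L^2}^2 .\]
For fKdV with $\alpha=\frac12$, the Hamiltonian thus controls $\||D|^{1/4}u\|_{L^2}$ when $\|\varphi\|_{L^2}<\|Q\|_{L^2}$. The proof of Theorem \ref{th:gwp} is complete.

\appendix
\section{Symbol estimates}\label{app}

We use two facts repeatedly. First, a bilinear symbol evaluated on a block of order four, at arguments such as $(\xi_1+\xi_2,\xi_3)$, is a sum of $O(\log M)$ dyadic pieces, each of which has $A$ norm bounded by its size. Second, by the integral form of the mean value theorem, shifting the two variables of size $M$ by opposite amounts $O(L)$, $L\ll M$, changes a symbol by a term of relative size $L/M$.

\subsection{The resonance function}
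\begin{lemma}\label{A1}
\emph{(a)} Let $x$ be large. Then $\omega'[x,y]\gtrsim x^{\alpha-1}$ for $0\le y\le x$, and
\[|\partial_x^i\partial_y^j\omega'[x,y]|\lesssim x^{\alpha-1-i}\langle y\rangle^{-j}\qquad\text{for }-1\le y\le2x.\]

\emph{(b)} On $\Gamma^3$, suppose that $\xi_1$ has the smallest modulus and that $M=\max|\xi_i|$ is large. Then $-\Omega_3/\xi_1=\omega[\xi_2,\xi_2+\xi_1]-c(\xi_1)$ is a symbol of size $M^\alpha$, and it is $\gtrsim M^\alpha$.
\end{lemma}
\begin{proof}
For $y\ge x/2$, write $\omega'[x,y]$ as an average of $\omega''$. For $y\le x/2$, differentiate the quotient, and note that $\int_{x/2}^x\omega''\gtrsim x^\alpha$ while $\int_y^{x/2}\omega''\ge-C$. This proves (a).

In (b) we may assume $0\le\xi_1\le\xi_2$. The upper bounds are clear. The expression equals $\int_0^1(\omega'(\xi_2+\tau\xi_1)-\omega'(\tau\xi_1))\,d\tau$, which is $\gtrsim\xi_2^\alpha$ by (a).
\end{proof}

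\subsection{The normal form}
\begin{lemma}\label{A2}
\emph{(a)} The function $B$ in \eqref{defB} is supported in $\{\xi_1+\xi_2\in I_k\}$. It is a symbol of size $M^{1-\alpha}/N$, and $B^{\rm s}$ is a symbol of size $M^{-\alpha}$, where $M$ is the largest frequency.

\emph{(b)} On a block $(k_1,k_2,k_3,-k)$, the cubic symbol in \eqref{f}, symmetrized in the two inputs $u$, has $A$ norm
\[\lesssim\frac MN\,\frac{L_2}{\max\{L_2,N\}^\alpha}\,\log M .\]
The cubic symbol in \eqref{fs} has $A$ norm $\lesssim M^{1-\alpha}\log M$.
\end{lemma}
\begin{proof}
(a) For $M\sim N$, the numerator has size $N$, is smooth at scale $N$, and vanishes when $\xi_1=0$ or $\xi_2=0$. For $M\gg N$ it equals $2\xi_2\chi(\xi_1+\xi_2)$, whose symmetrization is $(\xi_1+\xi_2)\chi(\xi_1+\xi_2)$. In both cases we conclude by Lemma \ref{A1}(b).

(b) The bound for \eqref{fs} is immediate from (a). The symbol in \eqref{f} is $-i(F_1+\dots+F_5)$, where
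\begin{gather*}
F_1=(\xi_1+\xi_2)B(\xi_1+\xi_2,\xi_3),\quad F_2=\xi_3B(\xi_1,\xi_2+\xi_3),\quad F_3=\xi_3B(\xi_2,\xi_1+\xi_3),\\
F_4=-\psi(\xi_1)(\tfrac{\xi_1}2+\xi_2+\xi_3)B(\xi_2,\xi_3),\quad F_5=-\psi(\xi_2)(\xi_1+\tfrac{\xi_2}2+\xi_3)B(\xi_1,\xi_3).
\end{gather*}
Each term is $O(M^{2-\alpha}N^{-1}\log M)$, which suffices if $L_2\sim M$. Let $L_2\ll M$, and assume by symmetry that $|k_1|\le|k_2|$.

Suppose first that $N\sim M$. Then exactly one input is high, and $\psi$ equals $0$ at this input and $1$ at the others. We need the bound $L_2N^{-\alpha}\log M$.
\begin{itemize}
\item If $\xi_3$ is high, then $F_1$ has a factor $O(L_2)$. Up to terms with such a factor, $F_2+F_5$ equals $\xi_3(B(\xi_1,\xi_2+\xi_3)-B(\xi_1,\xi_3))$, which is acceptable. The same applies to $F_3+F_4$.
\item If $\xi_2$ is high, then $F_5=0$, and $F_2,F_3$ have a factor $O(L_2)$. Up to such terms, $F_1+F_4$ equals $\xi_2(B(\xi_1+\xi_2,\xi_3)-B(\xi_2,\xi_3))$, which is acceptable.
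\end{itemize}

Suppose next that $N\le L_2$, so that two inputs are high. We need the bound $ML_2^{1-\alpha}N^{-1}\log M$. The term in which the two high inputs are added inside $B$ satisfies it, since $B$ is then evaluated at frequencies $\lesssim L_2$. So does any term with a factor $O(L_2)$, in particular $F_4$ and $F_5$. This settles the case where $\xi_3$ is low. If $\xi_1$ is low, what remains is
\[F_1+F_3=(\xi_1+\xi_2+\xi_3)B(\xi_1+\xi_2,\xi_3)+\xi_3\big(B(\xi_2,\xi_1+\xi_3)-B(\xi_1+\xi_2,\xi_3)\big).\]
The first term has a factor $O(N)$. The difference is taken at a fixed output frequency, and so gains $L_2/M$.
\end{proof}

\subsection{The modified energy}
\begin{lemma}\label{A3}
The function $\sigma_3$ in \eqref{a4} is an even symmetric symbol of size $M^{-\alpha}$. On a block of order four, with $\tL=\max\{L_2,N\}$, the following hold.
\begin{itemize}
\item[(a)] $\|a_4\|_A\lesssim L_2\tL^{-\alpha}\log M$.
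\item[(b)] On a diagonal block with $\xi_1,\xi_3>0$, we have $a_4=(\xi_1+\xi_2)(\xi_1+\xi_4)\sigma$ with $\|\sigma\|_A\lesssim M^{-1-\alpha}\log M$.
\item[(c)] On a block of $\mathcal N$, $a_4/\Omega_4$ is a symbol of size $\tL^{-\alpha}M^{-\alpha}$.
\item[(d)] Suppose $N_{k_1}\le\delta L_2$ and $L_2\sim M$, and regard $\sigma_\kk+\sigma_{(-k_1,k_2,k_3,k_4)}$ as a function of $(\xi_1,\xi_2,\xi_3)$. Its odd part in $\xi_1$ is a symbol of size $L_1M^{-1-2\alpha}$.
\end{itemize}
\end{lemma}
\begin{proof}
The first assertion follows from Lemma \ref{A1}(b) and the formula
\begin{equation}\label{s3f}
\sigma_3(\xi_1,\xi_2)=\frac{\nu[\xi_2,\xi_2+\xi_1]-\theta(\xi_1)}{\omega[\xi_2,\xi_2+\xi_1]-c(\xi_1)} .
\end{equation}

(a) Label the variables in increasing order. Each term of $a_4$ is $O(M^{1-\alpha}\log M)$, which suffices if $L_2\sim M$. Let $L_2\ll M$. The term $(i,j)=(1,2)$ vanishes unless $L_2\gtrsim N$, and has size $L_2^{1-\alpha}$. The term $(3,4)$ has size $L_2M^{-\alpha}$. By the symmetry of $\sigma_3$, the terms $(1,3)$ and $(1,4)$ add up to
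\[(\xi_1+\xi_3)\sigma_3(\xi_1,\xi_3)-(\xi_2+\xi_3)\sigma_3(\xi_1,\xi_3+\xi_2),\]
which has size $L_2M^{-\alpha}$. The same holds for the terms $(2,3)$ and $(2,4)$.

(b) Let $p=\xi_1+\xi_2$ and $p'=\xi_1+\xi_4$. Since $\sigma_3$ is even and symmetric, the terms $(1,2)$ and $(3,4)$ add up to
\[p\big(\sigma_3(\xi_1,\xi_2)-\sigma_3(\xi_1-p',\xi_2+p')\big).\]
This difference is taken at fixed $p$, so it equals $p'$ times a function of $A$ norm $O(M^{-1-\alpha}\log M)$. The terms $(1,4)$ and $(2,3)$ are treated in the same way. The terms $(1,3)$ and $(2,4)$ add up to $(\xi_1+\xi_3)(\sigma_3(\xi_1,\xi_3)-\sigma_3(-\xi_2,-\xi_4))$. This is smooth at scale $M$, has size $M^{1-\alpha}$, and vanishes on both hyperplanes $p=0$ and $p'=0$. So it can be divided by $pp'$.

(c) On these blocks $|\xi_i+\xi_j|\sim\max\{N_{k_i},N_{k_j}\}$ for all $i\ne j$. The proof of (a) therefore shows that $a_4$ is a symbol of size $L_2\tL^{-\alpha}$, with no logarithm. Next,
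\[\Omega_4=\Omega_3(\xi_1,\xi_2,-\xi_1-\xi_2)+\Omega_3(\xi_1+\xi_2,\xi_3,\xi_4).\]
If $L_1\le\delta L_2$, the first term is $O(L_1L_2^\alpha)$ and the second has modulus $\sim L_2M^\alpha$. On a harmonic block both have modulus $\sim M^{1+\alpha}$ and the same sign. So $\Omega_4$ is a symbol of size $L_2M^\alpha$ with $|\Omega_4|\gtrsim L_2M^\alpha$.

(d) Use \eqref{s3f} in the terms $(1,j)$ of $a_4$. The function in question is then built from $\theta(\xi_1)$, $c(\xi_1)$, $(\phi_{k_1}+\phi_{-k_1})(\xi_1)$ and functions smooth at scale $M$; here $\omega(\xi_1)=\xi_1c(\xi_1)$. All denominators are elliptic. The first three functions are even, and the others change by a term of relative size $L_1/M$ when $\xi_1$ changes sign.
\end{proof}

\end{document}
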